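# $C^r$-robust non-domination without tangencies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, for all large $r$ including $r=\infty$, every closed manifold of large dimension carries a $C^r$-open set of diffeomorphisms with an isolated homoclinic class that has no dominated splitting. None of these diffeomorphisms has a homoclinic tangency, and each has finitely many sinks and sources. Hence the theorems of Wen and of Bonatti–Díaz–Pujals fail in the $C^r$ topology. We also obtain robust heterodimensional cycles without dominated splitting that cannot be $C^r$-approximated by cycles with a heterodimensional tangency.

## 1. Introduction

Our aim is to show that, in high regularity, a diffeomorphism can lack domination persistently without being close to any tangency. We first recall the notions involved.

Let $f$ be a diffeomorphism of a closed manifold $M$. A *dominated splitting* on a compact invariant set is a $Df$-invariant splitting $E\oplus F$, with constant nonzero dimensions, such that $\|Df^nu\|/\|Df^nv\|$ decays exponentially, uniformly over unit vectors $u\in E$ and $v\in F$ at the same point.

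The *homoclinic class* of a saddle $P$ is the closure of the set of transverse homoclinic points of its orbit. It is always transitive. A nontransverse homoclinic point is a *homoclinic tangency*.

Two basic sets with different unstable dimensions form a *heterodimensional cycle* if the unstable set of each meets the stable set of the other. A *heterodimensional tangency* is a nontransverse intersection of a stable and an unstable manifold whose dimensions add up to more than $\dim M$.

In the $C^1$ topology, the absence of domination is explained by the following results.

- **Tangencies [W, Go].** If $f$ is not a $C^1$ limit of diffeomorphisms with homoclinic tangencies, then the stable and unstable spaces of its saddles of each index extend to a dominated splitting.
- **Sinks and sources [BDP, ABC].** If a homoclinic class has no dominated splitting, then $C^1$-small perturbations create arbitrarily many sinks or sources near it.
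- **Robust transitivity [Ma, DPU, BDP].** An infinite isolated set that remains transitive under $C^1$-small perturbations has a dominated splitting.

Much is known about the dynamics near a given tangency or cycle, in many cases in every $C^r$ topology [KS, BP, LT, Li, MT]. On surfaces, the absence of domination is described by a critical set [CP]. These works leave open whether the absence of domination forces tangencies, sinks or sources when $r>1$. Kiriki and Soma [KS] point out that the $C^2$ analogue of Wen's theorem is unknown, and they ask the second question below for $r=2$.

**Question 1.** Do the three results above hold in the $C^r$ topology?

**Question 2.** Is every heterodimensional cycle without dominated splitting a $C^r$ limit of cycles containing a heterodimensional tangency?

We answer both questions negatively for large $r$.

**Theorem A.** *There are integers $r_0,d_0$ with the following property. Every closed smooth manifold $M$ with $\dim M\ge d_0$ has a $C^\infty$ diffeomorphism $f$, a $C^{r_0}$ neighborhood $\mathcal U$ of $f$ and an open set $W\subset M$ such that, for every $g\in\mathcal U$:*

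1. *$\Lambda_g=\bigcap_{n\in\mathbb Z}g^n(W)$ is the homoclinic class of a saddle $P_g$, so it is compact, isolated and transitive;*
2. *$\Lambda_g$ has no dominated splitting;*
3. *$g$ has no homoclinic tangency. It has finitely many sinks and sources, and none of them lies in $W$.*

Thus all three results fail in $\mathrm{Diff}^r(M)$ for $r_0\le r\le\infty$, and they fail on an open set.

**Theorem B.** *On every such $M$ there is a $C^{r_0}$ neighborhood $\mathcal V$ of a $C^\infty$ diffeomorphism such that, for every $g\in\mathcal V$:*

1. *a basic set $\Gamma_g$ and a saddle $P_g$ form a heterodimensional cycle;*
2. *the closure of $W^u(\Gamma_g)\cap W^s(P_g)$ has no dominated splitting;*
3. *$g$ has no homoclinic tangency and no heterodimensional tangency on any cycle.*

The constants $r_0$ and $d_0$ are very large. We do not decide the case $r=2$, or whether a diffeomorphism that is $C^r$-robustly transitive on the whole manifold has a dominated splitting.

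### Outline of Proof of Theorem A

We construct a finite graph whose edges carry simple maps of $\mathbb R^m$, and which simulates itself at a small scale. A perturbation gives each edge an unknown error. After one simulation, the main part of the error depends only on the type of the edge, and the next simulation cancels it. So the errors stay small at every depth (Sections 2–5).

The graph also contains a hyperbolic loop, and passages between consecutive depths (Section 6). The copy of the loop at depth $n$ is a saddle. Its central multipliers stay bounded while its period tends to infinity, and this destroys domination. Cones are nevertheless preserved from one hyperbolic step to the next, and this excludes tangencies.

Several ideas come from elsewhere. Self-simulation with error correction is due to Gács [Ga], and our self-reference follows [DRS]. Cancelling static errors by conjugation is a technique of quantum control [KV, BG]. We also use nonreal multipliers as in [BV], a plug in the spirit of [Wi], and the blender of [BD].

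## 2. Words which cancel their errors

Write $\mathbb R^m=(\mathbb R^d)^{S+1}$ and call the factors *cells* $0,\dots,S$. Each cell has eight *alarm coordinates* $y_j,y_j'$ ($1\le j\le4$), three *scratch coordinates*, and $d-11$ *counters*, two of which are named $a$ and $b$. Let $Z_j$ be the set of all coordinates named $y_j$ or $y'_j$. We use the maximum norm and write $[R]=[-R,R]^m$.

Let $\nu$ be a negative power of $2$. The *elementary letters* are the following maps, each of which changes only $x_i$:
$$J_i: -x_i,\quad D_i^{\pm1}: 2^{\pm1}x_i,\quad T_i^{\pm1}: x_i\pm1,\quad L_{il}^{\pm1}: x_i\pm x_l,\quad Q_i^{\pm1}:\frac{x_i}{1\mp\nu x_i}.$$
The *shear* $L_{il}$ is allowed when $i\ne l$ lie in the same cell, are not both alarm coordinates, and are not the pair $\{a,b\}$. Two more letters, the *tests* $\Theta_1,\Theta_2$, act as the identity.

Words are applied from left to right. A word is *null* if its composition is the identity, and *plain* if it contains no shear. We write $\bar w$ for the inverse word. If each letter $\ell$ is replaced by $\ell\circ(\mathrm{id}+c_\ell)$, the first-order *error* of a word is the vector field defined by
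$$E(\ell)=c_\ell,\qquad E(ww')=E(w)+w^*E(w').$$

Let $\mathfrak a$ be the space of affine vector fields. Let $\mathcal C\supset\mathfrak a$ consist of the fields whose $i$-th component is a polynomial of degree at most $2$ in $x_i$, for each $i$, with arbitrary dependence on the other variables. Pull-back by a plain word preserves $\mathcal C$. A family $c=(c_\ell)$ is *removable* if $c_\ell\in\mathfrak a$ for the letters $J,D,T,L$, and $c_\ell\in\mathcal C$ for the letters $Q,\Theta$.

Put $N_i=Q_i^{1/\nu}$. This is the map $x_i\mapsto x_i/(1-x_i)$ on $x_i<1$. The *generators* are $J_i$, $D_i^{\pm1}$, $T_i^{\pm1}$, $L_{il}^{\pm1}$ and $N_i^{\pm1}$.

**Proposition 2.1.** *For each generator $\gamma$ and $j=1,2$ there is a word $\langle\gamma\rangle_j$, called a block, with the following properties.*

1. *Its composition is $\gamma$. Its only test is $\Theta_j$, which precedes every elementary letter. It contains shears only if $\gamma=L_{il}^{\pm1}$, and then only shears between $i$ and $l$.*
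2. *The orbit of a cube $X_\gamma$ along the block stays in $[R_0/2]$. Here $X_\gamma=[2]$ for affine $\gamma$, and $X_\gamma$ is a neighborhood of $0$ otherwise. These cubes and the constant $R_0\ge16$, a power of $2$, do not depend on $\nu$.*
3. *There is a linear map $c\mapsto v\in\mathfrak a$, independent of $\gamma$ and $j$, such that $E(\langle\gamma\rangle_j)=v-\gamma^*v$ on $X_\gamma$ for every removable family $c$ on $[R_0]$.*

By (3), the errors of all blocks come, to first order, from a single change of coordinates.

*Proof.* **Step 1: negation.** Let $R$ be a power of $2$. The map $u(t)=R^2/(t+2R)$ sends $[-R,R]$ into itself. It is a word in one coordinate: divide by $4$, apply $t\mapsto t/(1+2t/R)$, change sign, and add $R/2$. The second and fourth maps are conjugates of $N^{-1}$ and $T$ by powers of $D$.

Since $t\partial+u^*(t\partial)=-2R\partial$, the operator $(1+J^*)(1+u^*)(1+J^*)$ annihilates $\mathfrak g=\mathrm{span}(\partial,t\partial,t^2\partial)$. Multiplying these operators over all coordinates gives plain words $u_1=\mathrm{id},u_2,\dots,u_n$ that map $[R]$ into itself and satisfy $\sum u_i^*=0$ on $\mathcal C$.

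Let $w$ be a null word on $[R]$ with $E(w)\in\mathcal C$, and put $w_0=\prod_{i\ge2}u_i\bar u_i$. The word $\prod_{i\ge2}u_iww_0\bar u_i$ has error $-E(ww_0)+E(w_0)=-E(w)$ on $[R]$.

Now insert $\Theta_j$ before every elementary letter. The construction gives a null word with error $-c_{\Theta_j}$ on any prescribed cube. Placing it before $\Theta_j\gamma$ restores the error $c_\gamma$ of each affine generator. So we may forget the tests and work with generators, the errors of $N_i^{\pm1}$ being arbitrary elements of $\mathcal C$. Only finitely many words in the generators will be used, and they do not depend on $\nu$. Hence the cubes and $R_0$ can be chosen at the end.

**Step 2: available corrections.** Let $\mathcal E$ be the set of $\mathcal C$-valued errors of null words, regarded as germs at $0$ depending linearly on $c$. We use only plain words, except that the shears between $i$ and $l$ are allowed when treating $L_{il}$. By Step 1, $\mathcal E$ is a group. Write $\equiv$ for equality modulo $\mathcal E$.

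For null $w$ we have $E(uw\bar u)=u^*E(w)+E(u\bar u)$. Thus an element of $\mathcal E$ stays in $\mathcal E$ after pull-back by a plain word that moves $0$ sufficiently little. An $\mathfrak a$-valued element also stays in $\mathcal E$ after pull-back by an allowed shear. We need three further facts.

(a) *Every matrix over $\mathbb Z[1/2]$ acts on $\mathfrak g$ as an integer combination of pull-backs by words that move $0$ as little as we like.*

Indeed, the pull-backs by the translations by $\pm2^{-n}$ differ by $2^{1-n}\frac d{dt}$. The operator $\frac{d^2}{dt^2}$ is twice a matrix unit, and composing it with $D^*$ halves it. The operator $N^*-(N^{-1})^*$ sends $\partial,t\partial,t^2\partial$ to $-4t\partial,-2t^2\partial,0$. Composing with it on both sides gives all the matrix units.

(b) *If $\phi$ is a scalar and $\phi\,\partial_i\in\mathcal E$, then $\phi\,x_i\partial_i\in\mathcal E$. If $L_{il}$ is allowed, then also $\phi\,x_l\partial_i\in\mathcal E$.*

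This follows from (a) and $L_{il}^*(x_i\partial_i)=(x_i+x_l)\partial_i$.

(c) *If $F\in\mathcal E$ is $\mathfrak a$-valued, then $\mathcal E$ contains $F/2$ and the isotypic components of $F$ under the group of sign changes.*

Averaging gives $2^m$ times each component, so it suffices to halve components. On $\partial_i$ use $D_i^*$. On $\mathrm{span}(x_l\partial_i,x_i\partial_l)$ use $D_i^*+(D_i^{-1})^*-2$. For a diagonal field, differentiate in each $x_i$ and use (a).

**Step 3: affine generators.** Two affine words with the same composition have congruent errors. Let $v_1$ be the average of $E(\prod_{i\in I}J_i)$ over all sets $I$ of coordinates. By (c), $c_{J_i}\equiv v_1-J_i^*v_1$. Subtracting $v_1-\gamma^*v_1$ from every $c_\gamma$ does not change the errors of null words, so we may assume $c_{J_i}\equiv0$. If $\gamma$ commutes with a sign change, the components of $c_\gamma$ that are odd under it are now congruent to $0$.

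Thus $c_{T_i}\equiv\tau_i\partial_i+(\text{diagonal field})$. The relation $T_iJ_iT_i=J_i$ removes the diagonal part. A second subtraction, with $v_2=-\sum\tau_ix_i\partial_i$, gives $c_{T_i}\equiv0$. Put $v=v_1+v_2$.

Let $\gamma$ be $D_i$ or $L_{il}$. It conjugates each $T_p$ to a product of unit translations, so $\partial c_\gamma/\partial x_p\equiv0$ for all $p$. By commutation with sign changes, $c_\gamma$ is congruent to its diagonal part, plus its terms in $x_l\partial_i$ and $x_i\partial_l$ in the case of a shear. Hence $c_\gamma\equiv0$ by (b) and (c). The relation $\gamma^{-1}\gamma=\mathrm{id}$ deals with inverses.

These corrections can be realized on any cube. A linear field is invariant under homotheties, so we conjugate its null word by a strong contraction and cancel the conjugating words by Step 1. For a constant field we use $\partial_i=(T_i^*-1)(x_i\partial_i)$. So we may now assume that the affine generators have error $0$.

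**Step 4: the generator $N_i$.** Let $F$ be its error. By translation, define $\equiv$ at the points $-1,0,1/2$ of the $i$-th axis. For $l\ne i$, commutation gives $F\equiv u^*F$ when $u$ is $J_l$ or a small dyadic translation in $x_l$.

By (a), the identity of $\mathfrak g$ has the form $A(1-J^*)+A'\frac d{dt}$. Let $\Omega_l$ be $1$ minus this combination of pull-backs, acting in the coordinate $x_l$. Then $\Omega_lF\equiv F$, and $\Omega_l$ annihilates the $l$-th component of every field in $\mathcal C$. We apply these commuting operators in turn, with smaller and smaller displacements. This gives a field $F'\equiv F$ that has only an $i$-th component.

Fix the other variables. To first order, $N_i\circ(\mathrm{id}+F')$ is the Möbius map with matrix
$$\tilde N=\begin{pmatrix}1+t_1&t_2\\-1+t_3&1+t_4\end{pmatrix},\qquad t_1+t_2+t_4=0 .$$
We use the relation $NJN=J$ near $0$, with $J=\mathrm{diag}(1,-1)$, and the relation $TNT=NTN$ near $-1$. To first order, the lower left entry of $\tilde NJ\tilde N-J$ is $t_4-t_1$, and the first column of $T\tilde NT-\tilde NT\tilde N$ is $(t_2,\ t_1+t_3+t_4)$. These quantities determine all the $t_n$ over $\mathbb Z[1/2]$. Hence $F'\equiv0$ by (a). The inverse is treated as before. ∎

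## 3. A graph which simulates itself

### Constants

Let $K\ge80$ be an integer, to be fixed in Proposition 3.1. Put
$$r=4K,\qquad S=30K,\qquad X=[R_0],\qquad R_1=2^{10^4K}R_0,\qquad B=8R_1,\qquad \nu=1/(8B).$$
The last parameter to be chosen is a large power $k$ of $2$. Constants implied by $O(\cdot)$ do not depend on $k$. Put
$$\eta=2^{-k},\qquad \lambda=\eta^K,\qquad \sigma=\lambda^4,\qquad \Delta=100B\sigma .$$
A quantity is *negligible* if it is $O(\lambda^{500})$.

Let $\pi$ be the permutation of coordinates that exchanges $y_j,y_j'$ with $y_{j+2},y_{j+2}'$ for $j=1,2$, keeps cell $0$ in place, and moves the other cells cyclically, $1\to2\to\dots\to S\to1$.

Write $\mathbb R^m=E^-\oplus E^0\oplus E^+$. Here $E^+$ is spanned by all the coordinates $y'_j$, $E^0$ by one scratch coordinate $x^0$ of cell $0$, and $E^-$ by the rest. This splitting is $\pi$-invariant. We add one more letter,
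$$H=\mathrm{diag}(\lambda^6,\lambda^2,\lambda^{-2}).$$

### Macros

A *macro* is a word in the generators. It is meant to act on the *fine point* $\hat x=x/\lambda$.

- The macro of $J$, $D$ or $L$ is that generator.
- Contracting $x_l$ by a factor $\vartheta$, applying $L_{il}$ and expanding $x_l$ again adds $\vartheta x_l$ to $x_i$. Take scratch coordinates $z,z'$ of the same cell, other than $x_i$. The commutator of "add $\vartheta z'$ to $z$" with $T_{z'}$ adds $\vartheta$ to $z$. Its commutator with "add $\vartheta z$ to $x_i$" adds $\vartheta^2$ to $x_i$. With $\vartheta^2=\lambda$, this is the macro of $T_i$.
- The macro of $Q_i$ expands $x_i$ by $\eta/\lambda$, applies $N_i^{\nu/\eta}$, and contracts $x_i$ again.
- A *probe* expands one coordinate by $\lambda^{-1/2}$ and contracts it again.

Inverse letters use the inverse macros.

Next put $q=k/4-1$, $\mu=1/(2(q+1)R_1)$ and $\vartheta_1=\lambda^{1/2}\eta^{-2}$. A *kick* with source $x_i$ and target $y$ uses a scratch coordinate $z\ne x_i$. It first expands $x_i$ by $\eta/\lambda$. Then, for $j=0,\dots,q$, it does the following:

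- add $x_i$ to $z$ and contract $z$ by $\vartheta_1$;
- add $(-1)^{j+1}\binom qj z$ to $y$;
- expand $z$ again and subtract $x_i$ from it;
- if $j<q$, apply $N_i^{\mu/\eta}$.

Finally it applies $N_i^{-q\mu/\eta}$ and contracts $x_i$ again. Its only net effect is to add $\psi(\hat x_i)$ to $\hat y$, where, by partial fractions,
$$\psi(t)=\lambda^{-1/2}\eta^{-1}\,\frac{q!\,\mu^q\,t^{q+1}}{\prod_{j=1}^q(1-j\mu t)} .$$
This function satisfies
$$|\psi(t)|\le\lambda^{2000}\quad\text{for complex }|t|\le4R_0,\tag{3.1}$$
$$|\psi(t)|\ge\lambda^{-1/2}\eta^{-1/5}\quad\text{for real }|t|\ge R_1,\tag{3.2}$$
$$\psi(t)>0\quad\text{and}\quad k/8\le t\psi'(t)/\psi(t)\le k\quad\text{for }0<|t|\le\tfrac32R_1.\tag{3.3}$$
For (3.1), the fraction has modulus at most $4R_0(4R_0/R_1)^q$. For (3.2), it has modulus at least $(3e)^{-q}$, because $q!\ge((q+1)/e)^q$. For (3.3), differentiate $\log\psi$.

### Rounds

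The counters of cell $S$ store integers, in units of $\Delta$. An increment or decrement consists of $100B$ translation macros with $\vartheta^2=\sigma$. A *zero check* expands the counter by $\sigma^{-1}$ and contracts it again.

Consider a deterministic counter program that starts and ends with all its counters equal to zero. Suppose that it outputs each pair of a finite relation $\mathcal R$ exactly once, in two counters $p,p'$. We regard its flow chart as a graph. To check that a counter is positive, the chart transfers at least one unit to an auxiliary counter, one unit at a time, and checks that the first counter is zero. It then transfers the units back and checks that the auxiliary counter is zero.

The counters $a,b$, a *flag* and a *clock* are not used by the program. The *round* $(\mathcal R;a\to b)$ is the following flow chart.

1. Contract all counters except $a$ by $\sigma$.
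2. Run the program, incrementing the clock at every instruction. At each output, either go on or *pick*. A pick subtracts $p$ from $a$, makes a zero check of $a$, adds $p'$ to $b$, and increments the flag.
3. Decrement the clock any number of times and make a zero check of it. Decrement the flag once and make a zero check of it.
4. Add $p$ to $a$, subtract $p'$ from $b$, and expand all counters except $b$ by $\sigma^{-1}$.

### The graph

Split the coordinates of each cell into two sets
$$\alpha\supset Z_2\cup\{y_3',y_4',b\},\qquad \beta\supset Z_1\cup\{y_3,y_4,a\}.$$
Each letter $\ell$ has two *halves*. The first does not involve $a$, and the second does not involve $b$.

- If $\ell$ is elementary, one half is the macro of $\pi^{-1}\circ\ell\circ\pi$ and the other is empty.
- If $\ell=H$, the halves perform the contractions of $H$ first and its expansions last. Each of these counts as a separate macro.
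- If $\ell=\Theta_j$, put $(y,y')=(y_{j+2},y'_{j+2})$. In every cell, the first half kicks $y$ from each source in $\alpha$, and the second half kicks $y'$ from each source in $\beta$. The target is probed before and after every kick.

We now describe a graph $\mathcal G$, with edges labelled by letters and vertices numbered by integers. Let $\mathcal R_\ell$ be the set of pairs of vertices joined by an edge labelled $\ell$, and let $\mathcal R_=$ be the diagonal.

The *kernel* of $\mathcal G$ has a vertex called *home*. From home one runs through a buffer, then through one of several branches, and back to home through a second buffer. A buffer is the word $J_i^{2k^2}$, with $i$ in cell $0$. There is one branch for each letter $\ell$:
$$\text{first half of }\ell,\qquad(\mathcal R_\ell;a\to b),\qquad\text{second half of }\ell,\qquad(\mathcal R_=;b\to a).$$
Every generator $\gamma$ in the kernel is then replaced by a path spelling its block. We use $\langle\gamma\rangle_2$ in the second half of a test, and $\langle\gamma\rangle_1$ everywhere else.

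Outside the kernel there are a vertex $o$, a *start* vertex numbered $0$, an *end* vertex numbered $1$, and the following paths.

- A path $\Theta_1H$ from start to $o$, a loop $\Theta_1H$ at $o$, and an edge $\Theta_1$ from $o$ to end. These three tests are called *free*.
- The *entry*, from $o$ to home. It spells $\Theta_2$, then $\ell\ell^{-1}$ for every elementary letter $\ell$, and then contracts $a$ by $\sigma$.
- The *exit*, which leaves home, decrements $a$ once, expands $a$ by $\sigma^{-1}$, and ends with $\Theta_1$. It is followed by an edge $H$ to $o$.

In the entry and the exit, $\Theta_1$ is inserted before every elementary letter. Thus any two consecutive edges of $\mathcal G$ include a test.

This description is circular, since the programs must list the edges of the graph that contains them.

**Proposition 3.1.** *One can choose $d$ and $K$ so that such a graph exists for all large $k$. Moreover, on every correct run from home to home, the number of blocks and all stored integers are at most $\lambda^{-1/20}$.*

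*Proof.* Let an integer $e$ encode a counter program $\Pi$, the numbers $d,K,R_0$ and a table of blocks. Let $\mathcal G(e,k)$ be the graph described above, where the program of each round loads the number $2^{e'}(2k+1)$ by increments and then runs $\Pi$. Here $e'$ encodes $e$ and the name of the relation. This definition is not circular.

For fixed $e$, the graph consists of a bounded number of explicit paths of length $O(2^k)$, and the binomial coefficients in them have fewer than $k$ bits. So one Turing machine, given $(e',k)$, lists the required relation of $\mathcal G(e,k)$ in space $C_0k$. Here $C_0$ is an absolute constant, provided that $k$ is large in terms of $e$.

A Turing machine working in space $C_0k$ is simulated by a fixed counter program whose running time and values are at most $2^{C_1k}$, with $C_1$ depending only on the machine and $C_0$ [FMR]. Take this program as $\Pi$, take $d$ large enough for its counters, and put $K=40(C_1+2)$. The checks of positivity at most square the running time, up to a constant. Each instruction costs $O(k)$ blocks, and each half costs $O(1/\eta)$ blocks. The bound follows. ∎

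For an edge $e$ from $u$ to $u'$ with label $\ell$, let $\varphi(e)$ be the correct run through the branch of $\ell$ that picks $(u,u')$ and then $(u',u')$. Each program lists its whole relation, wherever the pick occurs. Therefore:

(3.4) *The number of times that $\varphi(e)$ passes through a given edge depends only on the label of $e$.*

For $x'\in\mathbb R^m$ put $\hat x=\pi^{-1}x'$. Let $\Phi_u(x')$ be the point $\lambda\hat x$, with the counter $a$ of cell $S$ replaced by $u\Delta+\sigma\lambda\hat x_a$. The fine value of any counter that holds an integer is read in the same way. By construction,
$$\varphi(e)\circ\Phi_u=\Phi_{u'}\circ\tilde\ell .$$
Here $\tilde\ell=\ell$ unless $\ell$ is a test. In each cell, $\tilde\Theta_j$ adds $\sum_{i\in\pi\alpha}\psi(x'_i)$ to $y_j$, and then adds $\sum_{i\in\pi\beta}\psi(x'_i)$ to $y_j'$.

An exact orbit along a part of such runs is *tame* if its fine point lies in $[2B]$ between macros and between kicks, and every kick has a fine source of modulus at most $\frac32R_1$. On a tame orbit each block $\langle\gamma\rangle_j$ starts well inside $X_\gamma$, so the orbit stays in $[R_0/2]$. Moreover, by the formulas above and (3.3):

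(3.5) *Within distance $\lambda^{50}$ of a tame orbit, a composition of consecutive letters has first and second derivatives at most $\lambda^{-50}$, and so does its inverse. This holds across up to three consecutive runs that include at most one run of an $H$-edge, together with an adjoining entry or exit.*

## 4. Confinement of pseudo-orbits

A path in $\mathcal G$, finite or infinite, is *complete* if its first vertex, when there is one, is start, and its last vertex, when there is one, is end. A *kernel stretch* is a maximal subpath in the kernel.

A *chain* along a complete path with labels $\ell_t$ is a sequence $x_t\in[B]$ with
$$|x_{t+1}-\ell_t(x_t)|\le\lambda^{800},$$
subject to one exception. If $\ell_t=\Theta_j$ and neither $x_t$ nor $x_{t+1}$ lies in $X$, then the inequality is not required for the coordinates in $Z_j$.

By Proposition 2.1(1), a block $\langle\gamma\rangle_j$ acts on a chain as $\gamma$ does, up to $O(\lambda^{800})$. The only exceptions are the coordinates in $Z_j$ and, if $\gamma$ is a shear involving one of them, the other coordinate of that shear.

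**Lemma 4.1.** *Every kernel stretch of a chain is the concatenation of the runs $\varphi(e)$ along a complete path.*

*Proof.* No generator in a round involves an alarm coordinate. So the counters follow the exact affine maps, with error $O(\lambda^{800})$ per block. The clock moves monotonically during step 2 and during step 3, and it must stay in $[-B,B]$. Hence the chain spends only $O(k/\sigma)$ consecutive steps in a round, and the accumulated error is negligible.

After step 1, every counter except $a$ has modulus at most $B\sigma$, up to a negligible error. Thus the flag, the clock and the counters of the program stay within $2B\sigma$ of their nominal multiples of $\Delta$. A zero check of a nonzero multiple would leave $[B]$. It follows that the program runs correctly and that exactly one pair $(u,u')\in\mathcal R$ is picked.

The zero check in the pick shows that $a$ began within $3B\sigma$ of $u\Delta$. At the end of the round, $b$ is within $2B\sigma$ of $u'\Delta$. The halves do not involve the counter that holds this integer, so consecutive picks match. Finally, the entry leaves the integer $0$ in $a$, and the exit can be passed only with the integer $1$. ∎

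**Lemma 4.2.** *On a kernel stretch and on its entry and exit, a chain stays in $X$. Along each run it is negligibly close to a tame exact orbit, whose fine points at home lie in $[B/2]$.*

*Proof.* We suppress negligible errors.

*Sources are bounded.* Consider a kick made of blocks $\langle\cdot\rangle_j$. By the choice of $\alpha$ and $\beta$, none of its three coordinates lies in $Z_j$. The errors of its blocks remain negligible. Indeed, its linear generators amplify them by at most $\lambda^{-3}$, and
$$(N^n)'(t)=(1+nN^n(t))^2=O(\eta^{-2})$$
when $|n|\le1/\eta$ and $N^n(t)$ is bounded. So the kick adds $\psi(\hat x_i)$ to the fine target and restores its other two coordinates.

The two probes bound the fine target by $2B\lambda^{-1/2}$. Hence $|\hat x_i|<R_1$ by (3.2), and the kick is nonnegative by (3.3).

*Middle times.* In the run of a test, call the end of the first round the *middle time*. The coordinates in $\alpha$ avoid $Z_1$, so they keep their fine values from their use as sources until the middle time. The coordinates in $\beta$ avoid $Z_2$, so they keep theirs from the middle time until their use as sources. Therefore the whole fine point lies in $[R_1]$ at every middle time.

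*Kicks are bounded.* Let $\tau<\tau'$ be consecutive middle times. Between them come the kicks on some $y'\in\{y_3',y_4'\}$, the run of at most one letter $\ell$ that is not a test, and the kicks on some $y\in\{y_3,y_4\}$.

Neither $y$ nor $y'$ lies in $Z_1\cup Z_2$. The other coordinate of a shear involving one of them is not an alarm coordinate. So $y$ and $y'$ follow the exact formulas from $\tau$ to $\tau'$. Computing backwards from $\tau'$ gives $|\hat y'|\le3R_1$ after its kicks. Computing forwards from $\tau$ gives $|\hat y|\le3R_1$ before its kicks. This includes the case $\ell=H$, which expands $y'$ and contracts $y$. Since kicks are nonnegative, all the intermediate values of the targets are bounded by $3R_1$ as well.

The same bounds hold at the ends of the stretch. The entry follows an edge $H$ and leaves $y$ unchanged, so $|\hat y|\le1$ there. The exit leaves $y'$ unchanged and precedes an edge $H$, so $|\hat y'|\le1$ there.

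*Conclusion.* Start from $\tau$ and go forwards one macro at a time. As long as the exact orbit is tame, the chain is in $X$, the exception in the definition of a chain does not apply, and (3.5) keeps the two negligibly close. The bounds above then show that the next macro is tame too. This takes us to the end of the macro of $\ell$, or to the end of the contractions if $\ell=H$.

The same induction, run backwards from $\tau'$, covers the remaining time. At the ends of the stretch it covers the entry and the exit. All the fine points at home lie in $[4R_1]=[B/2]$. ∎

## 5. Renormalization of perturbations

Put $\varepsilon=\lambda^{1000}$, $\varepsilon_i=\varepsilon\eta^{i/2}$ and $\delta=\varepsilon^{2r}$. We write $F^{(i)}$ for the components of a field $F$ in cell $i$.

A *system* consists of a removable family $c$ on $X$ with $\|c\|_{C^{r+1}}\le\lambda^{900}$, and a collection of *members*. A member is a complete path together with a map $G_t:X\to\mathbb R^m$ for each of its edges not labelled $H$. We require two conditions.

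- **(S1)** $G_t=\ell_t\circ(\mathrm{id}+c_{\ell_t}+\rho_t)$, where $\|\rho_t^{(i)}\|_{C^r}\le\varepsilon_i$ for $0\le i\le S$.
- **(S2)** Let $n\ge0$. Suppose that two times, in the same member or in different members, are the centers of identical kernel paths of $2n+1$ edges. Then their maps differ by at most $2^{-n}\delta$ in $C^0$.

An *orbit* of a member is a chain such that $x_{t+1}=G_t(x_t)$ whenever $x_t\in X$ and $\ell_t\neq H$.

Given a system, take $v$ from Proposition 2.1 and put $h=\mathrm{id}+v$. Consider each kernel stretch that is a concatenation of runs along a complete path. To each of these runs $\varphi(e)$, with $e$ going from $u$ to $u'$, associate the map
$$G'=\Phi_{u'}^{-1}\circ h\circ(\text{composition of the }G_t\text{ along }\varphi(e))\circ h^{-1}\circ\Phi_u .$$

**Proposition 5.1.** *For large $k$ the following hold.*

1. *The maps $G'$ form a system.*
2. *At every point whose exact orbit is tame, $G'$ is defined and is $\lambda^{900}$-close to $\tilde\ell$ in $C^1$. This includes $\ell=H$.*
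3. *Every orbit induces an orbit of the new system on each of its kernel stretches.*
4. *If $\ell\ne H$ and $x'\in X$, each point visited along $\varphi(e)$ depends on $x'$ with Lipschitz constant at most $1/2$.*

*Proof.* We use the following estimate twice. Suppose that $A=\sum\|F_j\|_{C^{r+1}}+\sum\|F'_j\|_{C^r}$ is small. On a slightly smaller cube, the composition of the maps $\mathrm{id}+F_j+F'_j$ equals $\mathrm{id}+\sum F_j+F'$, where
$$\|F'^{(i)}\|_{C^r}=O\Big(\sum_j\|F_j'^{(i)}\|_{C^r}+A^2\Big).\tag{5.1}$$
To see this, write the composition as a telescoping sum. All partial compositions are $O(A)$-close to the identity in $C^r$.

**Blocks.** All letters act cell by cell. By Proposition 2.1(3) and (5.1), a perturbed block conjugated by $h$ has the form $\gamma\circ(\mathrm{id}+Y)$, where
$$\|Y^{(i)}\|_{C^r}=O(\varepsilon_i+\lambda^{1800})=O(\varepsilon_i).\tag{5.2}$$
Together with (3.5), this proves (2).

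Assertion (3) follows from (2) and Lemmas 4.1 and 4.2. Note that $\tilde\Theta_j$ changes only $Z_j$. By (3.1), its kicks are $O(\lambda^{2000})$ if its input or its output lies in $X$.

**Charts.** Let $\ell\ne H$ and $x'\in[2R_0]$. Let $\Psi_j(x')$ be the exact position at the start of the $j$-th block of $\varphi(e)$, with the effects of completed kicks omitted. By (3.1), the omitted factors are $\mathrm{id}+O(\varepsilon^2)$ in $C^r$. Apart from them, $\ell^{-1}\circ G'$ is the composition of the maps
$$\Psi_j^{-1}\circ(\mathrm{id}+Y_j)\circ\Psi_j=\mathrm{id}+\Psi_j^*Y_j+O(\lambda^{-50}\varepsilon^2).$$
The derivatives of $\Psi_j$ are $O(\eta)$, which gives (4). The matrix $(D\Psi_j)^{-1}$ and its derivatives are $O(\lambda^{-10})$ in cell $S$, and $O(\lambda^{-2})$ in the other cells. Until the end of the proof of (S1) we number the cells as they were before applying $\pi$.

**Cell $S$.** There are at most $\lambda^{-1/20}$ blocks. So the components of $\sum_j\Psi_j^*Y_j$ in cell $S$ have norm at most $\lambda^{-11}\varepsilon_S=\lambda^4\varepsilon$. This is much smaller than $\varepsilon_1$, and we put all of it into the new remainder $\rho'$.

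**Cells $i<S$: dependence on the label only.** For each label and each block of the kernel, fix one reference passage through that block by a run with that label, if there is one. Let $\Psi$ and $Y$ be its chart and its field. Let $\mathcal P$ be the Taylor polynomial of $Y^{(i)}$ of degree $r-1$ at $\Psi(0)$.

At any other passage with that label, $\Psi_j$ differs from $\Psi$ only in the counters of cell $S$. The difference is $O(\lambda^3)$ in $C^{r+1}$. It comes from the stored integers and from the shears of a pick, and a counter is expanded only when it holds zero.

By (S2) we have $\|Y_j-Y\|_{C^0}=O(\delta)$, so $\|Y_j-Y\|_{C^{r-1}}=O(\varepsilon^2)$ by interpolation. Hence, in $C^r$,
$$Y_j^{(i)}\circ\Psi_j=\mathcal P\circ\Psi+O\big((\eta^r+\lambda^3)\varepsilon_i+\varepsilon^2\big).$$
After multiplication by $(D\Psi_j)^{-1}$ and summation, these remainders total $O(\eta\varepsilon_i)$. By (3.4), the sum of the main terms $\Psi^*\mathcal P$ depends only on $\ell$. We now split this sum into a removable part and a part that is $O(\eta\varepsilon_i)$.

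If $\ell$ is one of $J,D,T,L$, then $\Psi$ is affine with linear part $O(\lambda)$, and its inverse in cell $i$ is $O(\lambda^{-3/2})$. So $\Psi^*\mathcal P$ is affine up to $O(\lambda^{1/2}\varepsilon_i)$, which suffices.

For the other labels, inspect the macros. In cell $i$ there is one fine coordinate $t$ such that, with $z$ denoting the others,
$$\Psi(t,z)-\Psi(0)=\big(\phi(t),\ Az+\phi(t)\xi+F(t)\big).$$
The terms have the following properties.

- $\phi$ is a Möbius map with $|\phi'|\asymp\vartheta$ for some $\lambda\le\vartheta\le\eta$, and $\phi$ and its derivatives are $O(\vartheta)$.
- $A=O(\lambda)$, $A^{-1}=O(\lambda^{-3/2})$ and $|\xi|\le1$.
- $F$ is a partial sum of the current kick. It vanishes unless $\vartheta=\eta$, and it is $O(\lambda^{1/4})$ together with its derivatives.

The $t$- and $z$-components of $\Psi^*\mathcal P$ are
$$\mathcal P_t(\Psi)/\phi'\qquad\text{and}\qquad A^{-1}\big(\mathcal P_z(\Psi)-(\xi+F'/\phi')\,\mathcal P_t(\Psi)\big).$$
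In the second, the terms of degree at least $3$ in $z$ are $O(\lambda^{3/2}\varepsilon_i)$.

In the first, deleting $F$ costs $O(\lambda^{1/4}\eta^{-1}\varepsilon_i)$. What remains is a combination of the functions $\phi^n/\phi'$, with coefficients independent of $t$. These functions are quadratic polynomials in $t$ for $n\le2$, and they are $O(\vartheta^2)$ for $n\ge3$.

Outside the two halves we have $\vartheta=\lambda$, and the halves contain $O(1/\eta)$ blocks. So $\sum\vartheta^2=O(\eta)$. Hence the sum of the main terms lies in $\mathcal C$ up to $O(\eta\varepsilon_i)$.

**Conclusion.** The removable parts define a family $c'$ with $\|c'\|_{C^{r+1}}\le\lambda^{-3}\varepsilon$. By (5.1), the remainder in cell $i<S$ is $O(\eta\varepsilon_i)$, which is at most $\varepsilon_{i+1}$. Since $\pi$ fixes cell $0$, sends cell $S$ to cell $1$, and sends every other cell $i$ to cell $i+1$, condition (S1) holds.

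Now take two times of the new system as in (S2). A kernel edge is never the first or last edge of a complete path. Thanks to the buffers, the two underlying paths agree along the central run, and for at least $k^2+n$ further kernel edges on each side. So the new maps differ by at most $\lambda^{-60}2^{-k^2-n}\delta$. This is at most $2^{-n}\delta$ for large $k$. ∎

## 6. Passages between levels

Suppose we are given a system whose maps are defined on all of $\mathbb R^m$, also for the edges labelled $H$, and are $\lambda^{900}$-close in $C^1$ to their letters on $[2B]$. Call it *level* $0$. By an orbit of level $0$ we now mean a true orbit of these maps in $[B]$. Proposition 5.1 gives systems of levels $1,2,\dots$, each with fixed coordinates.

A complete path is *legal* if each of its kernel stretches is a concatenation of runs along a complete path of the next level, whose kernel stretches have the same property, and so on. The path of every orbit is legal. A legal path is *deep* if it stays in the kernel at every level.

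If a legal path is not deep, its $H$-edges of all levels form a sequence in time, which continues towards each infinite end. Between consecutive $H$-edges lies exactly one free test, possibly preceded by an entry or followed by an exit. By Lemma 4.2 and Proposition 5.1(2), the map from the output of one $H$-edge to the input of the next is one of
$$\tilde\Theta_1,\qquad\tilde\Theta_1\circ\lambda^{-1}\pi,\qquad\lambda\pi^{-1}\circ\tilde\Theta_1,\tag{6.1}$$
up to a negligible $C^1$ error. On level $0$, read $\tilde\Theta_1$ as the identity.

Write $x^s=(x^-,x^0)$, and consider a free test of level at least $1$ along an orbit. Because of the neighboring $H$-edges, its input has $x^s=O(\lambda)$ and its output has $x^+=O(\lambda)$. So all coordinates outside $Z_1$ are $O(\lambda)$. In each cell, the input value $t$ of $y_1'$ satisfies
$$t+\psi(\psi(t))=O(k\lambda).$$
By (3.1)–(3.3), $\psi(\psi(t))/|t|$ increases from $0$ to a large value as $t$ decreases from $0$, with logarithmic derivative at least $k$ with respect to $\log|t|$. So the left side has exactly two zeros in the relevant range, $0$ and some $t_*<-1$. Its derivative at both zeros has modulus at least $1$, and $t$ lies within $O(k\lambda)$ of one of them.

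These choices of zeros, one for each cell and each free test of level at least $1$, are the *marks* of the orbit.

**Proposition 6.1.** *Fix a member of level $0$ whose path is legal.*

1. *If the path is deep, it carries at most one orbit.*
2. *Otherwise, prescribe the marks, the value of $x^s$ at a finite left end, and the value of $x^+$ at a finite right end, these values having norm at most $4$. Then there is exactly one such orbit. If the path is finite, the complementary end values depend on the prescribed ones with derivative $O(\lambda)$.*
3. *Along an orbit, the derivative from the output of an $H$-edge to the output of the next has the form $\lambda^jH(A+O(\lambda^{1/4}))$, with $j\in\{0,\pm1\}$ and $\|A\|=O(k^2)$. The diagonal blocks of $A$ on $E^+$ and on $E^0\oplus E^+$ have inverses of norm at most $1$.*

*Proof.* (1) At every level, two orbits along a deep path lie in $X$ by Lemma 4.2. By Proposition 5.1(4), their distance is at most $2^{-n}\operatorname{diam}X$ for every $n$.

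(3) Each choice of marks at a free test determines a point of $E^+$ that $\tilde\Theta_1$ maps into $E^-\oplus E^0$. At that point $D\tilde\Theta_1$ is the identity outside the pairs $(y_1,y_1')$. On each pair its entries are $O(k^2)$, and its $(y_1',y_1')$ entry is $1+(\psi\circ\psi)'(t)$. This entry has modulus at least $1$. In the $\lambda^{1/2}$-neighborhood of the point, exact orbits are tame and the derivative varies by $O(\lambda^{1/4})$. Now use (6.1).

(2) By the implicit function theorem, an input $x^s$ and an output $x^+$ of size $O(\lambda)$ determine a unique passage through a free test with given marks. The dependence is Lipschitz with constant $O(k^4)$.

Take as unknowns, for each $H$-edge, its input $x^s$ and its output $x^+$, both of norm at most $B$. They determine its output $x^s$ and its input $x^+$ with Lipschitz constant $O(\lambda^2)$. By (6.1), the orbit equations become a fixed point equation for the sequence of unknowns, with Lipschitz constant $O(k^4\lambda)$ in the supremum norm. Its solution is an orbit, since it is tame at every lower level. The estimate for the end values follows from the first and last $H$-edges. ∎

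From now on $k$ is fixed and large.

## 7. Proof of Theorem A

Put $r_0=r$ and $d_0=m+3$, and let $\dim M\ge d_0$.

### A local model

Identify the start and end vertices of $\mathcal G$ to a single vertex $*$. Use coordinates $(\xi^s,x,\xi^u)$ on $\mathbb R^{\dim M-1}$, with $x\in\mathbb R^m$ and $\xi^u\in\mathbb R$. Give the vertices disjoint cubes $C^s_u\times C^u_u$ in the $\xi$-space.

To an edge from $u$ to $u'$ with label $\ell$ associate a map
$$(\xi^s,x,\xi^u)\mapsto(\theta\xi^s+\mathrm{const},\ \ell(x),\ \pm\theta^{-1}\xi^u+\mathrm{const}).$$
Its domain is $C_u^s\times[B]\times I$. The interval $I\subset\operatorname{int}C^u_u$ is mapped onto $C^u_{u'}$, and $C_u^s$ is mapped into $\operatorname{int}C^s_{u'}$. We take $\theta\le\lambda^{20}$ so small that the $x$-direction is $r$-normally hyperbolic.

Put $w^s=(\xi^s,x^-)$ and $w^u=(x^+,\xi^u)$. We add finitely many *extra loops* at $*$, of the form
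$$(w^s,x^0,w^u)\mapsto(A^sw^s+\mathrm{const},\ x^0/2,\ A^uw^u+\mathrm{const}),\qquad\|A^s\|,\ \|(A^u)^{-1}\|\le\lambda^3 .\tag{7.1}$$
The first component maps the $w^s$-box of $*$ into its interior, with $|x^-|\le1$. The inverse of the third component does the same for the $w^u$-box. The matrices are specified below. We choose constants and signs so that all these maps preserve orientation and have disjoint domains and disjoint images.

By the disc theorem, the maps extend to a diffeomorphism $F$ that is isotopic to the identity with compact support. Let $\mathcal N$ be the union of their domains. The maximal $F$-invariant set $\Lambda$ in $\mathcal N$ lies in $\operatorname{int}\mathcal N$. For the kernel, the entry and the exit, this follows from Lemma 4.2. Elsewhere it follows from the hyperbolicity of $H$ and of the extra loops.

### Insertion in $M$

Take a smooth function $0\le\chi\le1$ that vanishes near $\Lambda$ and equals $1$ outside $\mathcal N$. Take an increasing diffeomorphism $V$ of $\mathbb R$ such that:

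- $V(\zeta)=\zeta+10$ for large $|\zeta|$;
- $V(\zeta)>\zeta$ for $|\zeta|>1$, and $V(\zeta)<\zeta$ for $|\zeta|<1$;
- $V$ is affine near its fixed points $\mp1$, with slopes $\theta^{\pm1}$.

Let $F_\zeta$ be a smooth compactly supported isotopy that equals $F$ for $|\zeta|\le3$ and equals the identity for large $|\zeta|$. Apply first
$$(z,\zeta)\mapsto\big(z,\ (1-\chi(z))V(\zeta)+\chi(z)(\zeta+10)\big),$$
and then $(z,\zeta)\mapsto(F_\zeta(z),\zeta)$. The result is a diffeomorphism that equals a translation outside a compact set. A bounded orbit must have $|\zeta|\le1$ at all times, and therefore $\chi<1$ at all times. So it lies in $\Lambda\times[-1,1]$.

Take a gradient flow on $M$ of a Morse function with distinct critical values. Choose a flow box over a disc in a regular level, inside a band without critical values. For small $t$, the time-$t$ map is conjugate in this box to our translation on an arbitrarily long region. Insert the model there, and call the resulting diffeomorphism $f$.

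The regular levels outside the band give a filtration that persists for $g$ near $f$. The maximal $g$-invariant set in the band is close to $\Lambda\times[-1,1]$, where $\zeta$ moves from $1$ towards $-1$. Hence, apart from the continuations of the critical points, every periodic orbit, homoclinic orbit and cycle of $g$ stays near $\Lambda\times\{-1\}$ or stays near $\Lambda\times\{1\}$.

Let $W$ be a small neighborhood of $\Lambda\times\{-1\}$. We include $\zeta$ among the coordinates $\xi^s$ near $\Lambda\times\{-1\}$, and among the coordinates $\xi^u$ near $\Lambda\times\{1\}$.

Let $n_s$ be the dimension of $w^s$ in $W$. For every $0<j<\dim M$ other than $n_s$ and $n_s+1$, we take one extra loop with the following property. At its fixed point in $W$, the $j$-th and $(j+1)$-th multipliers, ordered by modulus, form a nonreal pair whose modulus differs from that of all the others. Let $P_g$ be the continuation of one of these fixed points.

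### Reduction to a system

The itinerary of an orbit near $\Lambda\times\{\pm1\}$ consists of extra loops and of complete paths in $\mathcal G$, which we call *excursions*.

Extend the letters to diffeomorphisms of $\mathbb R^m$ with bounded derivatives, and cut off the perturbation $g-f$. We use the invariant manifold theorem for normally hyperbolic sequences of maps [HPS, §§5–6], in the following form. Here $o(1)$ refers to $g\to f$ in $C^r$ and is uniform over all paths.

> Fix a path, the value of $\xi^s$ at a finite left end, and the value of $\xi^u$ at a finite right end. The orbits with these data and bounded $\xi$ fill an invariant sequence of $C^r$ graphs over the $x$-space. The maps $G_t$ induced on these graphs are $o(1)$-close to the letters in $C^r$. Two such maps differ by $O(4^{-n})$ in $C^0$ if their paths agree for $n$ steps on each side. Along each orbit, the tangent space of the graph has invariant complements $E^{ss}$ and $E^{uu}$. These three spaces are $o(1)$-close to the coordinate spaces.

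A finite end reduces to the bi-infinite case by continuing with affine product maps that fix the boundary value.

For $g$ close enough to $f$, all these sequences together form a system of level $0$, with $c=0$. This determines $\mathcal U$.

**Lemma 7.1.** *No periodic orbit near $\Lambda\times\{\pm1\}$ is a sink or a source. Suppose that a point $z\in W^s(p)\cap W^u(p')$ has its orbit near one of these two sets, where $p,p'$ are hyperbolic periodic points. If $\dim W^s(p)+\dim W^u(p')\ge\dim M$, then the intersection at $z$ is transverse.*

*Proof.* The period of a periodic kernel path is at least halved on passing to the next level. So an itinerary that is eventually periodic in both directions involves only finitely many levels. The outputs of its $H$-edges and extra loops therefore occur with bounded gaps.

At the output of an extra loop, use the coordinates of the model. At the output of an $H$-edge, use $E^{ss}$, $E^{uu}$ and, on the graph, the coordinates of the level of that edge. Along the orbit these coordinates have bounded distortion. Consider the cones
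$$\mathcal K^u=\{|(w^s,x^0)|\le\lambda|w^u|\},\qquad\mathcal K^{cu}=\{|w^s|\le\lambda|(x^0,w^u)|\}.$$
By Proposition 6.1(3) and (7.1), the derivative from one output to the next maps each cone into the cone of half its width. It at least doubles the vectors of $\mathcal K^u$. It at least halves the vectors whose images lie outside $\mathcal K^{cu}$.

So this individual orbit has a dominated splitting $E^s\oplus E^c\oplus E^u$, in which $E^s$ is contracted, $E^u$ is expanded and $\dim E^c=1$. This excludes sinks and sources. Moreover, $T_zW^s(p)$ is $E^s$ or $E^s\oplus E^c$, and $T_zW^u(p')$ is $E^u$ or $E^c\oplus E^u$. Transversality follows. ∎

The *code* of an orbit in $\Lambda_g$ consists of its itinerary and the marks of its excursions.

**Lemma 7.2.** *An orbit in $\Lambda_g$ is determined by its code. Every code whose excursions are legal and not deep is realized.*

*Proof.* For a single bi-infinite excursion this is Proposition 6.1.

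For any other excursion, prescribe $(w^s,x^0)$ at a finite left end and $w^u$ at a finite right end. The $\xi$-parts fix the graphs, and Proposition 6.1(2) then gives a unique orbit. If the excursion is finite, the complementary end values are a $\frac12$-Lipschitz function of the prescribed ones. This follows from Proposition 6.1(2) and the rates on $E^{ss}$ and $E^{uu}$.

A code can be cut at any passage through $o$, at any level. It can then be completed forwards by successive exits, or backwards by successive entries, until it reaches $*$. Thus a half-infinite excursion is a limit of finite ones. By uniqueness their orbits converge, so the same Lipschitz bound holds.

For the extra loops, the corresponding functions are $\frac34$-Lipschitz. The matching conditions at the visits to $*$ are therefore a fixed point problem for a contraction. Its solution stays near $\Lambda\times\{-1\}$, so it is an orbit of $g$. ∎

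*Proof of Theorem A.* Assertion (3) follows from Lemma 7.1 and the filtration.

To prove (1), note that the homoclinic class of $P_g$ lies in the compact set $\Lambda_g$. Conversely, let $z\in\Lambda_g$.

Suppose first that the itinerary of $z$ is not deep. Cut its code far in the past and far in the future, at passages through $o$ or $*$. Complete it to $*$ as above, and continue in both directions with the loop of $P_g$. By Lemmas 7.2 and 7.1 we obtain transverse homoclinic points of $P_g$. Every limit of these points has the code of $z$, so it equals $z$.

Suppose next that the itinerary is deep. Its level $n$ edge at time $0$ occurs in the run of a kernel edge. The label of that kernel edge also occurs on the entry. So, by (3.4), the same level $n$ edge occurs in a finite excursion that descends to level $n+2$ and returns. Because of the buffers on level $n-1$, the two itineraries, suitably shifted, agree for at least $2^{n-1}$ steps on each side of time $0$. By Lemma 7.2, $z$ is again a limit of transverse homoclinic points. This proves (1).

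To prove (2), suppose that $E\oplus E'$ is a dominated splitting on $\Lambda_g$. The nonreal multipliers of the extra loops force $\dim E\in\{n_s,n_s+1\}$.

Let $P_n\in\Lambda_g$ be the orbit that stays in the kernel at all levels below $n$ and follows the loop $\Theta_1H$ at level $n$, with all marks $0$. By Lemma 7.2 it is periodic, and its period is at least $2^n$. In the coordinates of level $n$, the derivative of its return map along the invariant graph is $H$, up to a negligible error. Hence its multipliers of ranks $n_s$, $n_s+1$ and $n_s+2$ have moduli between $\lambda^7$ and $\lambda^{-3}$, for all $n$.

Domination would make the ratio of two consecutive ones among them grow exponentially with the period. This contradiction proves (2). ∎

## 8. Proof of Theorem B

Add two more loops of the form (7.1), with $x^0/2$ replaced by $\phi_\pm(x^0)$. Here $\phi_\pm$ are increasing smooth embeddings of $[-B,B]$ into $(-3,3)$, with $\phi_\pm'\le2$ and
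$$\phi_\pm(t)=(3t\pm1)/2\qquad\text{for }|t|\le1.2 .$$
The isolation of $\Lambda$, the insertion in $M$ and Lemma 7.1 are unchanged. The orbits that avoid the new loops are those studied in Section 7. So, for $g$ in a $C^{r_0}$ neighborhood $\mathcal V$ of the new diffeomorphism, the homoclinic class of $P_g$ has no dominated splitting.

*Proof of Theorem B.* Let $\Gamma_g$ be the set of orbits in $W$ that use only the two new loops and satisfy $|x^0|\le1.1$. It is a horseshoe on which $x^0$ is expanded. Its unstable dimension therefore exceeds that of $P_g$ by one.

Call a graph over the $w^u$-box of $*$ a *vertical disc* if it is tangent to $\mathcal K^u$. The image of a vertical disc under any extra loop, old or new, contains another vertical disc. The coordinate $x^0$ varies by $O(\lambda)$ on such a disc.

If $|x^0|\le0.6$ on a vertical disc, apply the new loop whose sign is opposite to that of $x^0$ at its center. Then $|x^0|\le0.6$ on the new disc. Repeating this gives nested subdiscs, and hence a point of $W^s(\Gamma_g)$ in the original disc. This is the blender argument of [BD]. It applies to the local unstable manifold of $P_g$, so $W^u(P_g)$ meets $W^s(\Gamma_g)$.

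Conversely, $W^u(\Gamma_g)$ contains vertical discs. They meet the local stable manifold of $P_g$, which is a graph over $(w^s,x^0)$, transversely. This proves (1).

By the inclination lemma, the iterates of these discs accumulate in $C^1$ on every compact part of $W^u(P_g)$. So the closure of $W^u(\Gamma_g)\cap W^s(P_g)$ contains the homoclinic class of $P_g$. This proves (2).

Finally, every homoclinic orbit and every cycle lies near one of the sets $\Lambda\times\{\pm1\}$. There, Lemma 7.1 excludes homoclinic and heterodimensional tangencies between periodic points. Periodic points are dense in a basic set, and its invariant manifolds vary continuously in $C^1$. So a tangency between basic sets could be turned into a tangency between periodic points, by an arbitrarily $C^{r_0}$-small perturbation near the point of tangency. Since $\mathcal V$ is open, this proves (3). ∎
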